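\documentclass[a4paper,12pt]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\bbC{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\Qcos{\mathbb Q_{\cos}}
\newcommand\pair[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{defn}{Definition}

\title{Conjugate surfaces with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct Galois conjugate smooth projective surfaces which have
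  the same finite fundamental group and are not homotopy equivalent.
  The group can be a product of two cyclic groups, whereas a cyclic
  group is known to be impossible.

  We also determine how much of the Galois action the topology can
  see. If the universal cover is not spin and the geometric genus is
  large, the homeomorphism types of the conjugates are indexed by the
  embeddings of a number field. The fields which occur are exactly
  those contained in the field generated by the numbers
  $\cos(2\pi/q)$, where $q$ runs over the prime powers.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper concerns the topology of conjugate algebraic surfaces.
Applying an automorphism $\sigma$ of the field $\bbC$ to the equations
of a smooth projective variety $X$ gives a variety $X^\sigma$ with the
same Betti numbers, Chern numbers and finite covers. If both
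fundamental groups are finite, they are therefore isomorphic. We
answer the following question: are two conjugate surfaces with finite
fundamental group always homeomorphic?

\subsection*{Conjugate varieties}

Serre \cite{Ser64} found conjugate varieties with different
fundamental groups. For surfaces this is now known to be common: by
work of Bauer, Catanese and Grunewald \cite{BCG15} and of
González-Diez and Jaikin-Zapirain \cite{GJ15}, every automorphism of
$\Qbar$ other than the identity and complex conjugation changes the
fundamental group of some surface. The groups involved are necessarily
infinite.

In higher dimension other invariants are available. Abelson
\cite{Abe74} constructed conjugate projective varieties with finite
fundamental group and different homotopy types. Charles \cite{Cha09}
and Schreieder \cite{Sch14} showed that the real cohomology algebra
can change, in Schreieder's case even for simply connected varieties.
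For open varieties, Shimada \cite{Shi09} used transcendental lattices.

For projective surfaces with a small fundamental group, the known
results point the other way. Two conjugate surfaces which are both
simply connected are homeomorphic, by Freedman's theorem \cite{Fre82}.
The same is true if both have finite cyclic fundamental group, by the
classification of Hambleton and Kreck \cite[Theorem C]{HK93b}. As far
as we know, the case of a general finite group has remained open.

\subsection*{The homeomorphism types of the conjugates}

The answer is negative as soon as a second generator is allowed.

\begin{thm*}
  Let $p \equiv 1 \pmod 3$ be a prime. There is a smooth projective
  surface over $\Qbar$, with ample canonical bundle, all of whose
  conjugates have fundamental group $\Z/p^2 \times \Z/p^4$, and whose
  conjugates fall into exactly three homotopy types.
\end{thm*}

This is theorem \ref{thm:abelian}. To describe the general situation,
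put
\[ \Qcos = \Q\big(\cos(2\pi/q) : q \text{ a prime power}\big). \]
This field contains $\sqrt2$ and $\sqrt5$, but not $\sqrt3$. We say
that a number field $K \subset \bbC$ \emph{governs} a surface $X$ if,
for all $\sigma, \tau \in \Aut(\bbC)$, the following conditions are
equivalent:
\begin{itemize}
\item $X^\sigma$ and $X^\tau$ are homotopy equivalent;
\item $X^\sigma$ and $X^\tau$ are homeomorphic;
\item $\sigma$ and $\tau$ agree on $K$.
\end{itemize}

\begin{thm*}
  Every number field $K \subset \Qcos$ governs a smooth projective
  surface over $\Qbar$, with ample canonical bundle, all of whose
  conjugates have finite fundamental group.

  Conversely, for every finite group $G$ there is an integer $N(G)$
  with the following property. Let $X$ be a smooth projective surface
  all of whose conjugates have fundamental group $G$. If
  $p_g(X) \geq N(G)$ and the universal cover of $X$ is not spin, then
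  $X$ is governed by a number field contained in $\Qcos$.
\end{thm*}

The two halves are theorems \ref{thm:all-fields} and
\ref{thm:governed}. The surfaces of the first half satisfy the
hypotheses of the second, so the list of fields is exact for this
class of surfaces. In particular, a surface with finite fundamental
group can have arbitrarily many homotopy types among its conjugates.
We do not prove the converse for surfaces of small genus or with spin
universal cover. For those we obtain a statement only after a
connected sum (corollary \ref{corol:stable}).

\subsection*{The fundamental class of a finite cover}

The invariant we use is the image of the fundamental class of $X$ in
$H_4(G,\Z)$. Conjugation multiplies it by the inverse square of the
cyclotomic character. Results of Kreck \cite{Kre99} and of Hambleton
and Kreck \cite{HK93a} show that, in the range above, nothing else can
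change. It then remains to find classes on which automorphisms of $G$
cannot undo this multiplication, and to realise them on surfaces whose
fundamental group is exactly $G$.

Several ideas come from elsewhere. The use of a finite group with few
automorphisms to detect a cyclotomic twist goes back to Abelson
\cite{Abe74}. The principle that Galois symmetry acts on manifold
structures through an abelian quotient is due to Sullivan
\cite{Sul05}, in the simply connected case. Our surfaces are obtained
by combining the Godeaux--Serre construction \cite{Ser58} with a
variant of liaison \cite{PS74}.

\subsection*{Notations}

Surfaces are smooth and projective over $\bbC$, and carry their
complex orientation. Homology has integer coefficients.
\begin{center}
\begin{tabular}{l p{.78\textwidth}}
$G$ & a finite group, with classifying space $BG$ \\
$X$ & a connected surface \\
$X^\sigma$ & the base change of $X$ by $\sigma \in \Aut(\bbC)$ \\
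$S$ & an auxiliary surface, possibly disconnected \\
$P$ & an étale $G$-torsor over $S$ \\
$\chi$ & the cyclotomic character $\Aut(\bbC) \to \hat\Z^\times$,
  which is surjective \\
$b^\pm$ & the indices of the intersection form of a four-manifold \\
\end{tabular}
\end{center}

\section{The class of a torsor}

In this section we attach a class in $H_4(G)$ to a surface with a
$G$-torsor, and compute the effect of conjugation on it (proposition
\ref{prop:twist}). Recall that $H_4(G)$ is a finite group killed by
$|G|$.

\subsection{Definition and behaviour under conjugation}

\begin{defn}
  Let $P \to S$ be an étale $G$-torsor over a surface, and let
  $c: S(\bbC) \to BG$ be its classifying map. The \emph{class} of the
  torsor is $[S,P] = c_*[S] \in H_4(G)$.
\end{defn}

The class is additive in disjoint unions. By the Riemann existence
theorem, every topological $G$-torsor over $S$ is algebraic. It is
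defined over $\Qbar$ if $S$ is.

\begin{prop}
  \label{prop:twist}
  For every $\sigma \in \Aut(\bbC)$ we have
  $[S^\sigma, P^\sigma] = \chi(\sigma)^{-2}\, [S,P]$.
\end{prop}

\begin{proof}
  We may assume that $S$ is connected. Put $m = |G|$. The map
  $H^4(G,\Z/m) \to \Hom(H_4(G),\Z/m)$ is surjective, so it suffices to
  compare the values of a class $\alpha \in H^4(G,\Z/m)$ on the two
  sides.

  The torsor $P$ defines a class $\alpha(P) \in
  H^4_{\mathrm{et}}(S,\Z/m)$, which corresponds to $c^*\alpha$ under
  the comparison isomorphism. Let
  \[ \Tr: H^4_{\mathrm{et}}(S,\mu_m^{\otimes 2}) \to \Z/m \]
  be the isomorphism which sends the class of a point to $1$
  \cite[VI.11]{Mil80}. With $\zeta = e^{2\pi i/m}$, we have
  \[ \pair{\alpha,[S,P]} = \Tr\big(\alpha(P) \otimes \zeta^{\otimes 2}\big). \]

  The projection $\pi: S^\sigma \to S$ is an isomorphism of schemes.
  It preserves classes of points, hence traces, and
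  $\pi^*\alpha(P) = \alpha(P^\sigma)$. It pulls the constant function
  $\zeta$ back to $\sigma(\zeta) = \zeta^{\chi(\sigma)}$. Therefore
  \[ \pair{\alpha,[S,P]}
   = \Tr\big(\alpha(P^\sigma) \otimes (\zeta^{\chi(\sigma)})^{\otimes 2}\big)
   = \chi(\sigma)^2 \pair{\alpha,[S^\sigma,P^\sigma]}. \qedhere \]
\end{proof}

\subsection{Surfaces with finite fundamental group}

Let $M$ be a closed connected oriented four-manifold, with a chosen
isomorphism $\pi_1(M) \simeq G$. Its universal cover is a $G$-torsor,
and the image of $[M]$ in $H_4(G)$ will be called the \emph{class} of
$M$. Changing the isomorphism moves the class by an element of
$\Aut(G)$.

\begin{prop}
  \label{prop:conjugates}
  Let $X$ be a surface with fundamental group $G$ and class $x$, and
  suppose that $\pi_1(X^\sigma)$ is finite. Then $X^\sigma$ has
  fundamental group $G$ and class $\chi(\sigma)^{-2}x$. The two
  surfaces have the same $b^+$ and $b^-$, and their universal covers
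  are both spin or both not spin.
\end{prop}

\begin{proof}
  Let $P$ be the universal cover of $X$. The scheme $P^\sigma$ is
  isomorphic to $P$, so it is connected and has no non-trivial
  connected finite étale cover. Its fundamental group is finite, hence
  trivial. The first assertion now follows from proposition
  \ref{prop:twist}.

  The Euler characteristic and the signature are combinations of Chern
  numbers, and they determine $b^\pm$ because $b_1=0$. Finally, $P$ is
  spin if and only if $c_1(K_P)$ vanishes in
  $H^2_{\mathrm{et}}(P,\mu_2)$, a condition which depends only on the
  scheme.
\end{proof}

\section{Homeomorphism types of conjugate surfaces}

We first recall that the class is a complete invariant of
four-manifolds with fixed large Betti numbers, when the universal
cover is not spin (proposition \ref{prop:classification}). Combined
with the previous section, this gives the governing field of a surface
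(theorem \ref{thm:governed}).

\subsection{Stable classification and cancellation}

All manifolds in this subsection are closed, connected and oriented.
We use the two following results.

\begin{thm}[Kreck {\cite[Theorem C]{Kre99}}]
  \label{thm:kreck}
  Let $M$ and $M'$ be smooth four-manifolds with fundamental group $G$
  whose universal covers are not spin. Suppose that they have the same
  Euler characteristic, signature and class. Then
  $M \# r(S^2\times S^2)$ and $M' \# r(S^2\times S^2)$ are
  diffeomorphic for some $r$.
\end{thm}

This is the case of Kreck's theorem where the normal $1$-type is
$BSO \times BG$. The relevant bordism group is
$\Omega_4^{SO}(BG) = \Z \oplus H_4(G)$, whose two components are the
signature and the class.

\begin{thm}[Hambleton--Kreck {\cite[Theorem B]{HK93a}}]
  \label{thm:cancel}
  Let $M$ and $M'$ be topological four-manifolds with finite
  fundamental group, such that $M \# r(S^2\times S^2)$ and
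  $M' \# r(S^2\times S^2)$ are homeomorphic for some $r$. If $M$ has
  the form $M_0 \# (S^2 \times S^2)$, then $M$ and $M'$ are
  homeomorphic.
\end{thm}

For each $x \in H_4(G)$ which is the class of a smooth four-manifold
with fundamental group $G$, fix one such manifold $M_x$. Put
\[ N(G) = 2 + \max_x b_2(M_x). \]

\begin{prop}
  \label{prop:classification}
  Let $M$ and $M'$ be smooth four-manifolds with fundamental group $G$
  and classes $x$ and $x'$. Suppose that their universal covers are
  not spin, and that $b^\pm(M) = b^\pm(M') \geq N(G)$. The following
  conditions are equivalent:
  \begin{enumerate}
  \item $M$ and $M'$ are homeomorphic;
  \item $M$ and $M'$ are homotopy equivalent;
  \item $x' \in \Aut(G)\, x$, or the signature is zero and
    $-x' \in \Aut(G)\, x$.
  \end{enumerate}
\end{prop}

\begin{proof}
  A homotopy equivalence induces an automorphism of $G$ which sends
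  $x$ to $\pm x'$, the sign being its degree. It can reverse the
  orientation only if the signature is zero. Thus (1) implies (2), and
  (2) implies (3).

  Assume (3). After changing the identification of $\pi_1(M')$ with
  $G$, and possibly the orientation of $M'$ in the case of signature
  zero, we have $x=x'$. By the choice of $N(G)$, there are integers
  $a,b \geq 1$ such that
  \[ Y = M_x \,\#\, a\,\bbC\PP^2 \,\#\, b\,\overline{\bbC\PP}{}^2
     \,\#\, (S^2\times S^2) \]
  has the same $b^\pm$ as $M$. Its class is $x$ and its universal
  cover is not spin. By theorems \ref{thm:kreck} and \ref{thm:cancel},
  $Y$ is homeomorphic to both $M$ and $M'$.
\end{proof}

\subsection{The governing field}

\begin{defn}
  A surface $X$ with fundamental group $G$ is \emph{admissible} if all
  its conjugates have finite fundamental group, its universal cover is
  not spin, and $p_g(X) \geq N(G)$.
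\end{defn}

We identify $\hat\Z^\times$ with the Galois group of the maximal
cyclotomic extension of $\Q$. An element $u$ fixes $\Qcos$ if and only
if $u \equiv \pm1$ modulo each prime power. This means that each
$p$-adic component of $u$ is $\pm 1$, that is, $u^2=1$.

For $x \in H_4(G)$, define the set of \emph{multipliers}
\[ \Lambda(x) = \{ u \in \hat\Z^\times : ux \in \Aut(G)\,x \}. \]
It is a subgroup, because scalars commute with the action of
$\Aut(G)$. It is open, because $|G|\,x=0$.

\begin{thm}
  \label{thm:governed}
  An admissible surface $X$ is governed by a number field
  $K \subset \Qcos$. If $X$ has class $x$ and non-zero signature, $K$
  is the fixed field of the group
  \[ \{ u \in \hat\Z^\times : u^2 \in \Lambda(x) \}. \]
  If the signature is zero, the same holds with $\pm\Lambda(x)$ in
  place of $\Lambda(x)$.
\end{thm}

\begin{proof}
  The surface $X$ is regular and $p_g>0$, so
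  $K_X^2 \leq 9(1+p_g)$ by the classification of surfaces and the
  Bogomolov--Miyaoka--Yau inequality \cite{BHPV}. Noether's formula
  then gives
  \[ b^+ = 2p_g+1, \qquad b^- = 10p_g + 9 - K_X^2 \geq p_g. \]
  By proposition \ref{prop:conjugates}, we may apply proposition
  \ref{prop:classification} to $X^\sigma$ and $X^\tau$, whose classes
  are $\chi(\sigma)^{-2}x$ and $\chi(\tau)^{-2}x$. Its condition (3)
  says that $\chi(\sigma)/\chi(\tau)$ lies in the group of the
  statement. This group is open and contains every $u$ with $u^2=1$,
  so its fixed field is a number field contained in $\Qcos$.
\end{proof}

For arbitrary surfaces the same argument gives a weaker statement.

\begin{corol}
  \label{corol:stable}
  Suppose that $X$ and $X^\sigma$ have finite fundamental group, and
  that $\sigma$ fixes $\Qcos$. Then $X$ and $X^\sigma$ become
  homeomorphic after connected sum with
  $\overline{\bbC\PP}{}^2 \# (S^2\times S^2)$.
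\end{corol}

\begin{proof}
  The two classes are equal by proposition \ref{prop:conjugates}. The
  first summand makes theorem \ref{thm:kreck} applicable, and the
  second makes theorem \ref{thm:cancel} applicable.
\end{proof}

\section{Surfaces with a prescribed class}

Non-zero classes are easy to find on surfaces with a large fundamental
group, such as abelian surfaces. The purpose of this section is to
transfer them to surfaces whose fundamental group is $G$ (theorem
\ref{thm:realise}). We embed the given surface in a Godeaux--Serre
fivefold, blow it up, and take a complete intersection.

Throughout the section $G$ is non-trivial, and $(S,P)$ is defined over
$\Qbar$. All choices are made over $\Qbar$. We use the following form
of the Lefschetz theorem.

\begin{thm}[see {\cite[Part II, 1.2]{GM88}}]
  \label{thm:lefschetz}
  Let $B$ be a smooth connected projective variety of dimension $n$,
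  let $f: B \to \PP^r$ be a finite morphism, and let $L$ be a linear
  subspace of codimension $c$. Then the pair $(B,f^{-1}(L))$ is
  $(n-c)$-connected.
\end{thm}

\subsection{A fivefold containing the surface}

\begin{lemma}
  \label{lemma:fivefold}
  There are a smooth projective fivefold $W \supset S$ and an étale
  $G$-torsor $\tilde W \to W$ extending $P$, such that all conjugates
  of $\tilde W$ are connected and simply connected.
\end{lemma}

\begin{proof}
  The pull-back of a sufficiently ample line bundle on $S$ embeds $P$
  equivariantly in the projective space of a representation $V$ of
  $G$. Add six copies of the regular representation to $V$. The locus
  $Z \subset \PP(V)$ of points with non-trivial stabiliser then has
  codimension at least $6$, and it does not meet $P$. The projective
  variety $Q = \PP(V)/G$, of dimension $n$, contains $S$ and is smooth
  outside $Z/G$.

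  Choose a very ample line bundle $\mathcal L$ on $Q$ such that
  $\mathcal I_S \otimes \mathcal L$ is globally generated. Let $W$ be
  the zero locus of $n-5$ general sections of this sheaf. The linear
  system has no base point outside $S$. Hence $W$ misses $Z/G$, and by
  Bertini's theorem it is smooth of dimension $5$ outside $S$. Along
  $S$, the differentials of the equations are $n-5$ general sections
  of $N_{S/Q}^\vee \otimes \mathcal L$, taken in a space of sections
  which generates this bundle of rank $n-2$. They are dependent along
  a locus of codimension $4$ in $S$, which is empty. So $W$ is smooth.

  Its inverse image $\tilde W \subset \PP(V)$ is a $G$-torsor
  extending $P$. It is the inverse image of a linear space of
  codimension $n-5$ under the finite morphism defined by $\mathcal L$.
  The same description holds for its conjugates, so theorem
  \ref{thm:lefschetz} gives the last assertion.
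\end{proof}

\subsection{Complete intersections in the blow-up}

\begin{thm}
  \label{thm:realise}
  There is an admissible surface $X$ over $\Qbar$, with fundamental
  group $G$ and class $[S,P]$, whose canonical bundle is ample and
  whose signature is negative.
\end{thm}

\begin{proof}
  Take $W$ as in lemma \ref{lemma:fivefold}, with an ample divisor
  $H$. Let $\beta: W' \to W$ be the blow-up of $S$, with exceptional
  divisor $E$. The induced torsor $\tilde W'$ is the blow-up of
  $\tilde W$ along $P$, so all its conjugates are simply connected.

  Fix a multiple $d$ of $|G|$ such that $D = d\beta^*H - E$ is very
  ample. For a large integer $k \equiv -1 \pmod{2|G|}$, let $X$ be the
  smooth intersection of three general members of $|kD|$, and let
  $\tilde X \subset \tilde W'$ be its inverse image. By theorem
  \ref{thm:lefschetz}, the pair $(\tilde W',\tilde X)$ and all its
  conjugates are $2$-connected. Every conjugate of $X$ is thus
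  connected, with fundamental group $G$.

  \emph{The class.} The classifying map of $X$ factors through $W$.
  Since $S$ has codimension $3$, we have $\beta_*E=0$,
  $\beta_*E^2=0$ and $\beta_*E^3=[S]$. Hence
  \[ \beta_*[X] = k^3\big(d^3H^3 - [S]\big) \quad \text{in } H_4(W). \]
  On $H_4(G)$, the integer $d$ acts as $0$ and $k$ acts as $-1$. So
  the class of $X$ is $[S,P]$.

  \emph{The universal cover.} The canonical bundle of $X$ is the
  restriction of $K_{W'}+3kD$. The pull-back of this divisor to
  $\tilde W'$ has degree $3k-2$ on a line in an exceptional fibre, and
  this number is odd. As $H_2(\tilde X) \to H_2(\tilde W')$ is
  surjective, $K_{\tilde X}$ has odd degree on some homology class.
  Therefore $\tilde X$ is not spin.

  \emph{Numerical invariants.} For large $k$ the divisor $K_{W'}+3kD$
  is ample. The number $K_X^2$ tends to infinity with $k$, and so does
  $p_g(X) \geq K_X^2/9-1$. Finally, the signature is
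  \[ \tfrac13\big(p_1(W') - 3k^2D^2\big)\cdot k^3D^3
     = -k^5D^5 + O(k^3), \]
  which is negative for large $k$.
\end{proof}

\section{Groups with prescribed multipliers}

By theorems \ref{thm:governed} and \ref{thm:realise}, it remains to
find torsors whose class has a given group of multipliers. We use
abelian surfaces, and enlarge their deck group by a normal subgroup
which restricts its automorphisms (proposition
\ref{prop:multipliers}). This produces all the subfields of $\Qcos$ of
finite degree (theorem \ref{thm:all-fields}).

\subsection{A semi-direct product}

Let $q \geq 2$ be an integer, and let $J$ be a subgroup of
$(\Z/q)^\times$. Choose distinct primes $\ell_1,\dots,\ell_4$
congruent to $1$ modulo $q$, and elements
$\omega_i \in \F_{\ell_i}^\times$ of order $q$. Put
\[ T = (\Z/q)^4, \qquad V_1 = (\F_{\ell_1})^J, \qquad
   V_i = \F_{\ell_i} \quad (i=2,3,4). \]
Let $t \in T$ act on the coordinate of $V_1$ indexed by $j \in J$
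through $\omega_1^{jt_1}$, and on $V_i$ through $\omega_i^{t_i}$ for
$i \geq 2$. Define
\[ G = (V_1 \times V_2 \times V_3 \times V_4) \rtimes T, \]
and let $a_i \in H^1(G,\Z/q)$ be the homomorphism given by the
coordinate $t_i$.

Let $S$ be an abelian surface over $\Qbar$. Send an oriented basis of
$\pi_1(S) \simeq \Z^4$ to the standard generators of $T \subset G$,
and let $x \in H_4(G)$ be the class of the resulting torsor. Then
\begin{equation}
  \label{eq:toral}
  \pair{a_1 \cup a_2 \cup a_3 \cup a_4,\, x} = 1 \in \Z/q.
\end{equation}
The class $x$ is the image of the Pontryagin product of the four
generators of $T$. This product is multilinear, and in particular
$qx=0$.

\begin{prop}
  \label{prop:multipliers}
  The group $\Lambda(x)$ is the inverse image of $J$ in
  $\hat\Z^\times$.
\end{prop}

\begin{proof}
  Let $\phi \in \Aut(G)$. Each $V_i$ is a normal Sylow subgroup, so it
  is preserved by $\phi$. Hence $\phi$ induces an automorphism of the
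  quotient $T$ which permutes the characters of $T$ occurring in
  $V_i$. This gives $\phi^*a_i = a_i$ for $i \geq 2$, and
  $\phi^*a_1 = ja_1$ for some $j \in J$. If $\phi_*x = ux$, equation
  \eqref{eq:toral} shows that $u \equiv j \pmod q$.

  Conversely, let $h \in J$. Replace $t_1$ by $ht_1$ and
  $(v_j)_{j\in J} \in V_1$ by $(v_{jh})_{j \in J}$, leaving the other
  coordinates unchanged. This is an automorphism of $G$, and by
  multilinearity it sends $x$ to $hx$.
\end{proof}

\subsection{The fields which occur}

\begin{thm}
  \label{thm:all-fields}
  Every number field $K \subset \Qcos$ governs an admissible surface
  over $\Qbar$ with ample canonical bundle.
\end{thm}

\begin{proof}
  Let $U \subset \hat\Z^\times$ be the open subgroup fixing $K$. It
  contains the kernel of the squaring map. Its image $U^2$ is open in
  the compact group of squares, so there is an integer $q \geq 2$ such
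  that every square congruent to $1$ modulo $q$ belongs to $U^2$. Let
  $J$ be the image of $U^2$ in $(\Z/q)^\times$. For
  $u \in \hat\Z^\times$ we then have
  \[ (u^2 \bmod q) \in J \iff u^2 \in U^2 \iff u \in U. \]

  Take $G$ and $x$ as above. Theorem \ref{thm:realise} gives an
  admissible surface with class $x$, ample canonical bundle and
  non-zero signature. By theorem \ref{thm:governed} and proposition
  \ref{prop:multipliers}, it is governed by the fixed field of $U$.
\end{proof}

For example, $q=5$ and $J=\{1\}$ give a surface with fundamental group
\[ (\F_{11} \times \F_{31} \times \F_{41} \times \F_{61}) \rtimes (\Z/5)^4, \]
whose homotopy type changes exactly when $\sigma(\sqrt5) = -\sqrt5$.

\begin{corol}
  An automorphism of $\bbC$ preserves the homeomorphism type of every
  admissible surface if and only if it fixes $\cos(2\pi/q)$ for every
  prime power $q$. \qed
\end{corol}

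\section{Abelian groups with two generators}

For a product of two cyclic groups, the class of a torsor over an
abelian surface is always zero. We use instead elliptic surfaces which
are diffeomorphic to the product of a three-manifold and a circle
(lemma \ref{lemma:seifert}). A suitable combination of their classes
has only cubes as multipliers, which proves the first theorem of the
introduction.

\subsection{An isotrivial elliptic surface}

\begin{lemma}
  \label{lemma:seifert}
  Let $n>1$ be odd. There are a closed oriented three-manifold $M$ and
  a map $M \to B(\Z/n)$ sending $[M]$ to a generator of $H_3(\Z/n)$,
  such that $M \times S^1$ is diffeomorphic to a surface defined over
  $\Qbar$.
\end{lemma}

\begin{proof}
  Let $C$ be the smooth projective curve $y^n = (z^2-1)/(z^2-4)$. It
  is a Galois cover of $\PP^1$ with group $\Gamma = \Z/n$, totally
  ramified over four points, with local monodromies $1,1,-1,-1$. Let
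  $\Gamma$ act on the elliptic curve $F = \bbC/\Z[i]$ by translation
  by $1/n$. The surface $(C \times F)/\Gamma$ is defined over $\Qbar$.
  Separating real and imaginary parts identifies it with
  $M \times S^1$, where $M = (C \times S^1)/\Gamma$.

  Consider the Borel construction $Y = C \times_\Gamma E\Gamma$. Up to
  homotopy, it is a sphere with four holes, with a copy of $B\Gamma$
  attached along each boundary circle. The Mayer--Vietoris sequence
  gives
  \[ H_3(Y) = H_3(\Gamma)^{\oplus 4}, \qquad
     H_1(Y) = \Gamma^{\oplus 4} / \pair{(1,1,-1,-1)}. \]

  The manifold $M$ is homotopy equivalent to the total space of a
  circle bundle over $Y$. Its Euler class $e$ restricts to the same
  generator of $H^2(\Gamma,\Z)$ on each copy of $B\Gamma$. Cap product
  with this generator is an isomorphism $H_3(\Gamma) \to H_1(\Gamma)$.
  Let $\eta \in H_3(\Gamma)$ correspond to $1$. The Gysin sequence
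  \[ H_3(M) \to H_3(Y) \xrightarrow{\cap\, e} H_1(Y) \]
  shows that $[M]$ maps to $v \cdot (\eta,\eta,-\eta,-\eta)$ for some
  unit $v$ of $\Z/n$.

  The homomorphism $(g_1,\dots,g_4) \mapsto g_1-g_2$ is well defined
  on $H_1(Y)$, and gives a map $Y \to B\Gamma$. Multiplication by $r$
  on $\Gamma$ acts on $H_3(\Gamma)$ by $r^2$. So the image of $[M]$ is
  $2v\eta$, which is a generator because $n$ is odd.
\end{proof}

\subsection{A class whose multipliers are cubes}

Let $p \equiv 1 \pmod 3$ be a prime, and let
$G = \Z/p^2 \times \Z/p^4$, with standard generators $e_1,e_2$. Denote
by $a,b \in H^1(G,\Z/p^2)$ the two coordinates modulo $p^2$. Denote by
$s,t \in H^2(G,\Z) = \Hom(G,\Q/\Z)$ the characters with values
$(1/p^2,0)$ and $(0,1/p^4)$ on $(e_1,e_2)$. For $x \in H_4(G)$, put
\[ f(x) = \big(\pair{a \cup b \cup s,\, x},\ \pair{a \cup b \cup t,\, x}\big)
   \in (\Z/p^2)^2. \]

\begin{prop}
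  \label{prop:all-classes}
  The map $f$ is an isomorphism, and every element of $H_4(G)$ is the
  class of a torsor over a surface defined over $\Qbar$.
\end{prop}

\begin{proof}
  Apply lemma \ref{lemma:seifert} with $n=p^2$. Map $\pi_1(M)$ to
  $\pair{e_1}$ as in the lemma, and the generator of $\pi_1(S^1)$ to
  $e_2$. On $M \times S^1$, the class $t$ comes from the circle, so it
  vanishes. The class $a \cup s$ comes from a generator of
  $H^3(\Z/p^2,\Z/p^2)$, so its value on $[M]$ is a unit. The class
  $x_1$ of this torsor therefore satisfies $f(x_1) = (v_1,0)$, with
  $v_1$ a unit.

  Taking $n=p^4$ and exchanging the roles of $e_1$ and $e_2$ gives in
  the same way a class $x_2$ with $f(x_2) = (0,v_2)$, where $v_2$ is a
  unit. So $f$ is surjective. By the Künneth formula
  $H_4(G) \simeq (\Z/p^2)^2$, hence $f$ is bijective and $x_1,x_2$
  generate $H_4(G)$. Disjoint unions of copies of the two surfaces
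  give all classes.
\end{proof}

\begin{prop}
  \label{prop:cubes}
  If $f(x) = (p,1)$, then $\Lambda(x)$ consists of the units which are
  cubes modulo~$p$.
\end{prop}

\begin{proof}
  An automorphism of $G$ has the form
  \[ \phi(e_1) = \alpha e_1 + p^2\gamma e_2, \qquad
     \phi(e_2) = \beta e_1 + \delta e_2, \]
  with $\alpha$ and $\delta$ prime to $p$. We have
  $\phi^*a = \alpha a + \beta b$ and $\phi^*b = \delta b$. Also
  $b \cup b = 0$, since $p$ is odd. Thus
  \[ \phi^*(a \cup b) = \alpha\delta\, a \cup b, \qquad
     \phi^*s = \alpha s + p^2\beta t, \qquad
     \phi^*t = \gamma s + \delta t, \]
  and consequently
  \[ f(\phi_*x) = \alpha\delta \cdot (p\alpha,\ p\gamma+\delta). \]
  If $\phi_*x = ux$, then $\alpha^2\delta \equiv u \equiv
  \alpha\delta^2 \pmod p$. It follows that $\alpha \equiv \delta$ and
  $u \equiv \alpha^3 \pmod p$.

  Conversely, a unit which is a cube modulo $p$ is congruent to some
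  $w^3$ modulo $p^2$, because $p \neq 3$. By the same formula,
  multiplication by $w$ on $G$ sends $x$ to $w^3x$.
\end{proof}

\begin{thm}
  \label{thm:abelian}
  There is an admissible surface over $\Qbar$, with ample canonical
  bundle and fundamental group $\Z/p^2 \times \Z/p^4$, which is
  governed by the cubic subfield of $\Q(e^{2\pi i/p})$. Its conjugates
  have exactly three homotopy types.
\end{thm}

\begin{proof}
  By proposition \ref{prop:all-classes}, theorem \ref{thm:realise}
  applies to the class $x$ with $f(x)=(p,1)$. The square of a unit $u$
  is a cube modulo $p$ if and only if $u$ is. Theorem
  \ref{thm:governed} and proposition \ref{prop:cubes} therefore
  identify the governing field with the fixed field of the cubes in
  $(\Z/p)^\times$.
\end{proof}

The universal covers of these conjugates are simply connected and have
isomorphic odd indefinite intersection forms, so they are homeomorphic
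\cite{Fre82}. The three homotopy types are thus quotients of a single
topological four-manifold by three free actions of the same abelian
group.

\end{document}
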